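# The number of local minima concentrates in every pure multi-species spherical spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auffinger and Chen bounded the mean number of local minima of the spherical bipartite model below a given level. They stated the prediction that in the pure case this number concentrates around its mean. We prove this for every pure model of total degree at least three, with any number of species, any proportions, and at every level where the mean tends to infinity. We also prove that the extreme values converge to an explicit Poisson process, so that the ground state energy has Gumbel fluctuations.

## 1. Introduction

Fix integers $k\ge1$ and $p_1,\dots,p_k\ge1$ with $P=\sum_sp_s\ge3$. Let $n=n_1+\dots+n_k\to\infty$ with $n_s/n\to\lambda_s>0$. Let $T$ be a tensor with independent standard Gaussian entries. On the product of unit spheres $\mathbb M=\prod_sS^{n_s}\subset\prod_s\mathbb R^{n_s+1}$, define
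$$H(\sigma)=\langle T,\sigma_1^{\otimes p_1}\otimes\cdots\otimes\sigma_k^{\otimes p_k}\rangle .$$
Then $\mathbb EH(\sigma)H(\sigma')=\xi(r):=\prod_sr_s^{p_s}$, where $r_s=\sigma_s\cdot\sigma_s'$.

For $u\in[-\infty,\infty)$, let $\mathcal N(u)$ be the number of local maxima of $H$ with value at least $u$. Sign changes $\sigma_s\mapsto\epsilon_s\sigma_s$ with $\prod_s\epsilon_s^{p_s}=1$ preserve $H$. Maxima therefore come in *orbits* of size $\kappa$, where $\kappa=2^k$ if all $p_s$ are even and $\kappa=2^{k-1}$ otherwise.

For $k=2$ and $N=n+2$, the field $\sqrt NH$ is the pure $(p,q)$ Hamiltonian of Auffinger and Chen [AC]. Since $H$ and $-H$ have the same law, their number $\mathrm{Crt}_{N,0}(t)$ of local minima has the law of $\mathcal N(-\sqrt Nt)$. The case $p=q=1$ is excluded from their complexity theorem too.

### Previous results

The paper [AC] has two main theorems. The first, on the high-temperature free energy, has been extended to all temperatures by Chen and Mourrat [CM]; see also [CIM]. The second gives non-matching bounds on $N^{-1}\log\mathbb E\,\mathrm{Crt}_{N,0}(t)$ and is followed by the prediction of concentration. The best results in that direction are the following.

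- McKenna [M] found the exact exponential rate of the mean for bipartite models.
- Kivimae [K] treated $k=2$ and $p,q\ge97$, at levels strictly between the threshold energy $E_\infty$ and the ground state energy $E_0$. There the second moment of the number of critical points equals the squared mean up to a factor $e^{o(N)}$. This gives the ground state energy to leading order, but not convergence of the ratio of the count to its mean.
- For all pure models, the leading order of the ground state energy follows from Subag [S2] together with [CM].
- For $k=1$, the mean was computed in [ABČ]. Subag [S1] proved concentration strictly between $E_\infty$ and $E_0$. Subag and Zeitouni proved Poisson convergence of the extremes [SZ1]. For $p\ge32$ they also proved concentration of the number of all critical points at the remaining levels [SZ2].

### New results

Put
$$B(w)=1+\sum_s\frac{p_s}{w_s},\qquad L(w)=\sum_s\lambda_s\log(1+w_s).$$
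For $y>0$, let $\omega_s=\omega_s(y)$ be the positive root of $\lambda_s\omega^2=p_sy^2(1+\omega)$, and set
$$E(y)=yB(\omega),\qquad \Sigma(y)=\tfrac12\big(L(\omega)-yE(y)\big).$$
By Lemma 1 below, $E$ has a unique minimum point $y_\infty$, and $\Sigma$ has a unique zero $y_0>y_\infty$. Set $E_\infty=E(y_\infty)$ and $E_0=E(y_0)$. For $y>y_\infty$ put
$$\mathfrak c(y)=\frac1{\sqrt{2\pi E'(y)}}\prod_s\Big(\frac{2+2\omega_s}{2+\omega_s}\Big)^{1/2}.$$
A superscript $(n)$ means that $\lambda_s$ is replaced by $n_s/n$.

**Theorem 1.** Let $u_n\in[-\infty,\infty)$ be any sequence with $\mathbb E\mathcal N(u_n)\to\infty$. Then
$$\mathbb E\left|\frac{\mathcal N(u_n)}{\mathbb E\mathcal N(u_n)}-1\right|\longrightarrow0 .$$
The hypothesis is necessary, even for convergence in probability. It holds for $u_n=\sqrt n\,e$ with any fixed $e\in[-\infty,E_0)$. In that case $n^{-1}\log\mathcal N(u_n)\to\Sigma(y)$ in probability, where $y\ge y_\infty$ solves $E(y)=\max(e,E_\infty)$.

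**Theorem 2.** Let $b_n=nE_0^{(n)}-(\log n)/(2y_0^{(n)})$. Let $\Xi_n$ be the point process of the values $\sqrt nH(\sigma)-b_n$, with one local maximum $\sigma$ from each orbit. Then $\Xi_n$ converges in law to the Poisson process with intensity $\kappa^{-1}\mathfrak c(y_0)e^{-y_0h}\,dh$. Moreover,
$$\mathbb P\Big(\sqrt n\max_{\mathbb M}H\le b_n+h\Big)\longrightarrow\exp\Big(-\frac{\mathfrak c(y_0)}{\kappa y_0}e^{-y_0h}\Big).$$

To my knowledge, both theorems are new for every model with $k\ge2$. For $e\le E_\infty$, and in particular for the total number of local minima, Theorem 1 appears to be new even for $k=1$. When all $p_s=1$, Theorem 2 gives the limit law of the injective norm of a real Gaussian tensor of any order $k\ge3$ and any aspect ratios. We make no claim about mixed models.

### Method

We follow the second moment scheme of [S1, K], applied to a truncated count. There are two new ingredients.

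1. An algebraic identity, (9), reduces the required two-point inequality to the variational formula for $E_0$. This works for all degrees and needs no numerics.
2. Log-concavity and entropy show that the Hessian determinants at two nearly orthogonal points decorrelate, even at the spectral edge.

The last step of Theorem 2 adapts the invariance argument of [SZ1].

We use the Kac–Rice formula [AW, Theorems 6.2 and 6.4] in the following form. Let $Z$ be a smooth Gaussian vector field with nondegenerate one-point laws and almost surely nondegenerate zeros. Let $g\ge0$ be a function of jointly Gaussian smooth fields. Then
$$\mathbb E\sum_{Z(t)=0}g(t)=\int\mathbb E\big[|\det\nabla Z(t)|\,g(t)\,\big|\,Z(t)=0\big]\,p_{Z(t)}(0)\,dt .$$
By Sard's theorem, $H$ is almost surely a Morse function. Positive constants $c,C$ do not depend on $n$, which is always taken large.

## 2. One-point estimates

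**Lemma 1.** We have
$$E'(y)=1-\sum_s\frac{p_s}{2+\omega_s},\qquad\Sigma'(y)=-yE'(y).$$
The points $0<y_\infty<y_0$ exist and are unique, and $E_\infty^2>\lambda_s$ whenever $p_s=1$. Furthermore, $\min_{w>0}B(w)L(w)=E_0^2$, while
$$E_1^2:=\inf\Big\{B(w)L(w):\ w\in(0,\infty)^k,\ \sum_s\frac{p_s}{2+w_s}\ge1\Big\}>E_0^2.\tag{1}$$

*Proof.* Solving the quadratic gives
$$p_sy/\omega_s=\tfrac12\Big(\sqrt{p_s^2y^2+4p_s\lambda_s}-p_sy\Big),$$
whose derivative is $-p_s/(2+\omega_s)$. This yields the formula for $E'$, and also $E(y)>\sqrt{\lambda_s}$ if $p_s=1$. Each $\omega_s$ increases from $0$ to $\infty$, so $E'$ increases strictly from $1-P/2<0$ to $1$. This gives $y_\infty$.

Let $\Phi(y,w)=\frac12(yB(w)+L(w)/y)$. For fixed $y$ it is coercive on $(0,\infty)^k$, with unique minimizer $\omega(y)$. The minimum is $\Phi(y)=E(y)+\Sigma(y)/y$, and
$$\Phi'(y)=\partial_y\Phi(y,\omega)=-\Sigma(y)/y^2 .$$
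Comparing these two formulas gives $\Sigma'=-yE'$. Since $\Sigma(0+)=0$, the function $\Sigma$ is positive up to a point $y_0>y_\infty$ and negative afterwards.

Thus $\Phi(y)$ strictly decreases up to $y_0$ and strictly increases afterwards. Consequently $\min\Phi(y,w)=E_0$, and every minimizing sequence converges to $(y_0,\omega(y_0))$. Now $\min_y\Phi(y,w)=\sqrt{B(w)L(w)}$. Since $E'(y_0)>0$, a neighbourhood of $\omega(y_0)$ is excluded in (1). ∎

Fix $\sigma$ and an orthonormal tangent frame adapted to the product, and let $s(i)$ be the species of direction $i$. Put $\Delta=\mathrm{diag}(p_{s(i)})$. Rescale the Euclidean derivatives as in [K]:
$$X_i=p_{s(i)}^{-1/2}\partial_iH,\qquad W_{ij}=(p_{s(i)}p_{s(j)})^{-1/2}\partial_i\partial_jH .$$
Then $H(\sigma)$, $X$ and $W$ are independent, and $X$ is standard Gaussian. The entries $W_{ij}$, $i\le j$, are independent centered Gaussians of variance $(1+\delta_{ij})V_{s(i)s(j)}$, where $V_{st}=1-\delta_{st}/p_s$. By Euler's identity, the Riemannian Hessian is $\Delta^{1/2}(W-H(\sigma))\Delta^{1/2}$.

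In *standard coordinates* we drop the entries of variance zero and normalize the others. The law of $W$ is then a standard Gaussian measure $\gamma$. Put
$$f_u(W)=\det(u-W)\mathbf 1\{u-W\succ0\},\qquad m(u)=\mathbb Ef_u(W),\qquad\mu_u=\frac{f_u}{m(u)}\gamma\quad(u>0).$$
By Kac–Rice, the values of the local maxima have intensity
$$I(u)=\frac{e^{-u^2/2}}{\sqrt{2\pi}}\,m(u)\prod_s|S^{n_s}|\Big(\frac{p_s}{2\pi}\Big)^{n_s/2}.\tag{2}$$
Restricting to maxima whose matrix $W$ has a given spectral property multiplies $I(u)$ by the $\mu_u$-probability of that property.

The function $f_u(W)$ is jointly log-concave in $(u,W)$. Marginals of log-concave functions are log-concave (Prékopa), so $m$ and $I$ are log-concave.

**Lemma 2.**

(a) For $\varepsilon>0$, $\ \mathbb P(\lambda_{\max}(W)>\sqrt n(E_\infty+\varepsilon))\le e^{-cn}$.

(b) Let $y_n\to y>y_\infty$ and $u=\sqrt nE^{(n)}(y_n)$. Then $\|f_u\|_{L^2(\gamma)}\le Cm(u)$ and
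$$I(u)=(\mathfrak c(y)+o(1))\,e^{n\Sigma^{(n)}(y_n)}.$$
Also $n^{-1/2}\operatorname{tr}(u-W)^{-1}\to E(y)-y$ in probability.

(c) For $\varepsilon>0$, $\ \mathbb P(\lambda_{\max}(W)\le\sqrt n(E_\infty-\varepsilon))\le e^{-cn^2}$.

*Proof.* In finite-$n$ formulas we take $\lambda_s=n_s/n$ and omit superscripts. Set $g_s=\omega_s/(y(1+\omega_s))$ and $\bar g=\sum_s\lambda_sg_s$. The definitions give
$$\lambda_sg_s^2=\frac{p_s}{1+\omega_s},\qquad\bar g=E-y,\qquad\frac1{g_s}+\sum_tV_{st}\lambda_tg_t=E.\tag{3}$$

(a) We use a Gaussian comparison, as in [HS]. Fix a probability vector $\alpha$ and consider vectors $v$ with $|v_s|^2=\alpha_s$. With $R_s=v_s\cdot v'_s$,
$$\mathbb E(v^TWv-v'^TWv')^2=4\sum_{s,t}V_{st}(\alpha_s\alpha_t-R_sR_t)\le8\sum_s(V\alpha)_s(\alpha_s-R_s).$$
The right side is the increment variance of $\sum_s2\sqrt{(V\alpha)_s}\,G_s\cdot v_s$, where $G$ is standard Gaussian. By Sudakov–Fernique and (3),
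$$n^{-1/2}\,\mathbb E\max_vv^TWv\le2\sum_s\sqrt{\lambda_s\alpha_s(V\alpha)_s}\le\sum_s\Big(\frac{\alpha_s}{g_s}+\lambda_sg_s(V\alpha)_s\Big)=E(y).$$
Take $y=y_\infty$. A finite net of vectors $\alpha$, the bound $\mathbb E\|W\|\le C\sqrt n$ and Gaussian concentration give (a).

(b) Let $\varepsilon=(E(y)-E_\infty)/3$ and $S=\operatorname{tr}\psi(W/\sqrt n)$, where $\psi(x)=\log\max(|u/\sqrt n-x|,\varepsilon)$. By the Hoffman–Wielandt inequality, $S$ is $C$-Lipschitz in standard coordinates.

We always have $|\det(u-W)|\le n^{n/2}e^S$. By (a), $f_u=n^{n/2}e^S$ with probability at least $1-e^{-cn}$. Gaussian concentration therefore shows that $m(u)$ and $\|\det(u-W)\|_2$ are both within constant factors of $n^{n/2}e^{\mathbb ES}$. This proves the $L^2$ bound. With (a) and Cauchy–Schwarz, it also gives $m(u)\sim\mathbb E\det(u-W)$.

Only involutions contribute to this expected determinant, as in [GG]. Let $Z,Z_1,\dots,Z_k$ be independent standard Gaussians and put $\zeta_s=\mathrm iZ+Z_s/\sqrt{p_s}$. Since $\mathbb E\zeta_s\zeta_t=-V_{st}$, Wick's formula gives
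$$\mathbb E\det(u-W)=\mathbb E\prod_s(u+\zeta_s)^{n_s}.$$
Shift $Z$ by $\mathrm i\sqrt n\bar g$ and $Z_s$ by $\sqrt n\lambda_sg_s/\sqrt{p_s}$. By (3), the expectation becomes
$$e^{n\bar g^2/2}\prod_s\Big(\frac{\sqrt n}{g_s}e^{-\frac1{2(1+\omega_s)}}\Big)^{n_s}\cdot\ \mathbb E\prod_s\Big[\Big(1+\frac{g_s\zeta_s}{\sqrt n}\Big)e^{-g_s\zeta_s/\sqrt n}\Big]^{n_s}.\tag{4}$$

The last integrand tends to $\exp(-\frac12\sum_s\lambda_sg_s^2\zeta_s^2)$. To dominate it, fix $Z$ and shift $Z_s$ further by $-\mathrm i\sqrt{p_s}Z/(2+\omega_s)$. Since $|(1+\zeta)e^{-\zeta}|\le e^{|\zeta|^2/2}$, the shifted integrand has modulus at most
$$\exp\Big(\frac{1-E'(y)}2Z^2+\sum_s\frac{Z_s^2}{2(1+\omega_s)}\Big).$$
Every coefficient stays bounded away from $1/2$ from below, so dominated convergence applies. Integrating first over the $Z_s$ and then over $Z$, the last expectation in (4) tends to
$$\Big[E'(y)\prod_s\frac{2+\omega_s}{1+\omega_s}\Big]^{-1/2}.$$
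Insert this and $|S^d|\sim\sqrt2(2\pi \mathrm e/d)^{d/2}$ into (2). The prefactor is $\mathfrak c(y)$. The exponent, divided by $n$, is $\frac12(L(\omega)+y\bar g+\bar g^2-E^2)=\Sigma$.

It follows that $n^{-1}\log(m(\sqrt n\,e)/n^{n/2})$ has a limit $\Omega(e)$ for $e>E_\infty$, with
$$\Omega'(E(y))=E(y)-y,\qquad\Omega''(E(y))=1-1/E'(y).$$
Let $\varrho$ be any limit point of the mean spectral measures of $W/\sqrt n$. By (a) and symmetry, it is supported in $[-E_\infty,E_\infty]$. The comparison with $\mathbb ES$ gives $\Omega(e)=\int\log(e-x)\,\varrho(dx)$. Differentiating, and using (a) and concentration of Lipschitz spectral statistics, gives the limit of the trace.

(c) Since $\Omega''(e)\to-\infty$ as $e\downarrow E_\infty$, every such $\varrho$ has $E_\infty$ in its support. Hence the $C$-Lipschitz statistic $\operatorname{tr}(W/\sqrt n-E_\infty+\varepsilon)_+$ has mean at least $cn$. It vanishes with probability at most $e^{-c'n^2}$. ∎

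The next lemma gives a window that contains almost all maxima. Let $W_2$ denote $W$ with one index of each species deleted.

**Lemma 3.** Fix $\delta>0$ and $K\ge4E_\infty$. There are levels $u^K=(E_\infty+o(1))\sqrt n$ such that, with $C$ independent of $K$,
$$\int_{-\infty}^{u^K}I\le\frac CK\int_{u^K}^\infty I,\qquad\int_{\sqrt n(E_0+\delta)}^\infty I\to0.\tag{5}$$
The following hold uniformly for $u\in U_K:=[u^K,\sqrt n(E_0+\delta)]$.

(i) $\|f_u(W)\|_2+\|f_u(W_2)\|_2\le e^{o(n)}m(u)$.

(ii) The barycenter of $\mu_u$, in standard coordinates, has norm at most $CK$.

(iii) $\mu_u(\lambda_{\min}(u-W)<1/n)\le K/\sqrt n$.

*Proof.* For $u>0$, the function $(\log m)'(u)=\int\operatorname{tr}(u-W)^{-1}d\mu_u$ is continuous and nonincreasing. By Lemma 2(b,c) and Cauchy–Schwarz,
$$m(\sqrt n(E_\infty-\varepsilon))\le e^{-cn^2}m(\sqrt n(E_\infty+\varepsilon)).$$
So $(\log m)'>K\sqrt n$ at $\sqrt n(E_\infty-\varepsilon)$. At $\sqrt n(E_\infty+\varepsilon)$, concavity gives $(\log m)'/\sqrt n\to\Omega'(E_\infty+\varepsilon)<K$. We can therefore choose $u^K=(E_\infty+o(1))\sqrt n$ with $(\log m)'(u^K)=K\sqrt n$.

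Then $(\log I)'(u^K)\ge K\sqrt n/2$, so log-concavity gives $\int_{-\infty}^{u^K}I\le2I(u^K)/(K\sqrt n)$. Since $m$ increases, $I\ge cI(u^K)$ on $[u^K,u^K+n^{-1/2}]$. This proves the first part of (5). The second follows from Lemma 2(b) and log-concavity.

For (i), use $f_u\le f_{u+\varepsilon\sqrt n}$ and apply Lemma 2(b) to $W$ and to $W_2$. Both norms are at most
$$e^{o(n)}m(u+\varepsilon\sqrt n)\le e^{K\varepsilon n+o(n)}m(u),$$
and $\varepsilon$ is arbitrary.

The measure $\mu_u$ is invariant under signed permutations within each species, so its barycenter is diagonal. Gaussian integration by parts and this symmetry give
$$\Big|\int W_{ii}\,d\mu_u\Big|\le2\int(u-W)^{-1}_{ii}d\mu_u\le\frac{2K\sqrt n}{n_{s(i)}},$$
which proves (ii). Markov's inequality for $\operatorname{tr}(u-W)^{-1}$ proves (iii). ∎

## 3. The two-point density

Let $\sigma,\sigma'$ have overlap $r\in(-1,1)^k$. Primes denote quantities at $\sigma'$. Write
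$$x=\xi(r),\qquad z_s=r_s^2,\qquad\rho_s=\frac{\partial_s\xi(r)}{p_s},\qquad1+w_s=\frac{1-\rho_s^2}{1-z_s}.$$
We discard the null set where $x=0$ or some $z_s=|x|$. Off this set, $\rho_s=x/r_s$ and $w_s\ne0$.

Let $\Pi_s=\mathrm{span}(\sigma_s,\sigma'_s)$. At each of the two points, use a frame with one tangent vector in each $\Pi_s$, completed by a common orthonormal basis of the spaces $\Pi_s^\perp$. Index the latter directions by $j,l$.

Restrict $H$, $\partial_jH$ and $\partial_j\partial_lH$ ($j\le l$) to $\prod_s\Pi_s$. The resulting processes are all independent, because in adapted bases they involve disjoint sets of entries of $T$. Their covariances are $\xi$, $\partial_{s(j)}\xi$ and $(1+\delta_{jl})\partial_{s(j)}\partial_{s(l)}\xi$, respectively. Accordingly, split $W=(W_0,W_1,W_2)$ into three parts:

- the $k\times k$ corner $W_0$, determined by the restriction of $H$;
- the $(n-k)\times k$ block $W_1$, whose row $j$ is determined, like $X_j$, by the restriction of $\partial_jH$;
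- the remaining block $W_2$.

In particular, $X_j$ and $X_j'$ have correlation $\rho_{s(j)}$.

Let $Y\in\mathbb R^{k+1}$ consist of $H(\sigma)$, indexed by $0$, and the $k$ in-plane components of $X$. The pair $(Y,Y')$ is nondegenerate. Indeed, $H((a_s\sigma_s+b_s\sigma'_s)_s)$ is a multihomogeneous polynomial in $(a,b)$ with a nondegenerate Gaussian coefficient vector. The vector $Y$ is linearly equivalent to the coefficients of total $b$-degree at most one, and $Y'$ to those of total $a$-degree at most one. These two sets are disjoint because $P\ge3$.

Write $r_s=\cos\theta_s$, and orient the in-plane directions so that they increase $\theta_s$. Differentiating $\prod_s\cos^{p_s}\theta_s$ gives
$$Q:=\mathbb E\,YY'^T=x\,vv^T-\mathrm{diag}\big(0,(x/z_s)_s\big),\qquad v=\big(1,(-\sqrt{p_s}\tan\theta_s)_s\big).$$
The vectors $(Y\pm Y')/\sqrt2$ are independent, with covariances $\mathrm{Id}\pm Q$. Put
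$$A_\pm=1\pm\frac1x+\sum_s\frac{p_s(1-z_s)}{z_s\mp x}.$$
The rank-one update formulas give
$$0<d_\pm:=\det(\mathrm{Id}\pm Q)=\pm xA_\pm\prod_s\Big(1\mp\frac x{z_s}\Big),\qquad(\mathrm{Id}\pm Q)^{-1}_{00}=1-\frac1{A_\pm}.\tag{6}$$
The $d_\pm$ extend to continuous semialgebraic functions on $[-1,1]^k$ that do not depend on $n$ and are positive in the interior. Łojasiewicz's inequality bounds such functions below by a power of the distance to the boundary. Hence
$$d_\pm^{-1}+\|(\mathrm{Id}\pm Q)^{-1}\|\le C\prod_s(1-z_s)^{-C}.\tag{7}$$

Let $\nu$ be the law of the overlap of two independent uniform points of $\mathbb M$. Its density is at most $Cn^{k/2}\prod_s(1-z_s)^{(n_s-2)/2}$. By Kac–Rice, ordered pairs of maxima with values $u,u'$ and overlap $r$ have intensity
$$I(u)I(u')\,J\,\Lambda\ \nu(dr)\,du\,du'.\tag{8}$$
Here $J$ is the ratio of the joint density of values and gradients to the product of the two marginal densities:
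$$J=(d_+d_-)^{-1/2}\prod_s(1-\rho_s^2)^{-(n_s-1)/2}\exp\Big(\frac{(u+u')^2}{4A_+}+\frac{(u-u')^2}{4A_-}\Big).$$
The other factor is
$$\Lambda=\frac{\mathbb E_*[f_u(W)f_{u'}(W')]}{m(u)m(u')},$$
where $\mathbb E_*$ conditions on $H(\sigma)=u$, $H(\sigma')=u'$ and $X=X'=0$.

**Proposition 4.** There are $\delta,c>0$ with the following property. Let $|\lambda'-\lambda|\le\delta$, let $e,e'\in[E_\infty-\delta,E_0+\delta]$, and put $e_\pm=(e\pm e')/2$. Then
$$\frac{e_+^2}{A_+}+\frac{e_-^2}{A_-}-\frac12\sum_s\lambda'_s\log(1+w_s)\le-c|r|^2.$$

*Proof.* Since $w_s=(z_s^2-x^2)/(z_s(1-z_s))$, we have the identity
$$A_++A_-=2B(w).\tag{9}$$
By (6), one of $A_\pm$ is negative and the other has the sign of $\prod_sw_s$.

If $z_s$ is the largest coordinate of $z$, then $\rho_s^2\le z_s^{P-1}\le z_s^2$, so $w_s\ge z_s\ge|r|^2/k$. It therefore suffices to bound the left side by $-c\sum_{s:w_s>0}\log(1+w_s)$.

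*Case 1: all $w_s>0$.* The inequality $1-\rho_s^2\le\sum_t(p_t-\delta_{st})(1-z_t)$ gives
$$\sum_s\frac{p_s}{2+w_s}=\sum_s\frac{p_s(1-z_s)}{(1-z_s)+(1-\rho_s^2)}\ge1.$$
So $B(w)L(w)\ge E_1^2$ by (1). By (9), the positive one of $A_\pm$ exceeds $2B(w)$. Hence
$$\frac{e_+^2}{A_+}+\frac{e_-^2}{A_-}\le\frac{(E_0+\delta)^2}{2B(w)}\le\frac{(E_0+\delta)^2}{E_1^2}\cdot\frac{L(w)}2 .$$
Also $\sum_s\lambda'_s\log(1+w_s)\ge(1-C\delta)L(w)$. Since $E_1>E_0$, the claim follows for small $\delta$.

*Case 2: some $w_s<0$.* Then $z_s^2<x^2=\prod_tz_t^{p_t}$. This forces $p_s=1$, and it can hold for only one $s$. So both $A_\pm$ are negative, and (9) gives
$$2(1+1/w_s)\le2B(w)<A_+<0.$$
Consequently $2/A_+\le w_s/(1+w_s)\le\log(1+w_s)<0$. For small $\delta$, Lemma 1 gives $e_+^2\ge\lambda_s'$. Thus
$$\frac{e_+^2}{A_+}+\frac{e_-^2}{A_-}\le\frac{\lambda'_s}2\log(1+w_s).$$
This cancels the term of species $s$, and the claim follows. ∎

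From now on, $U_K$ is defined with this $\delta$. For each fixed $C_1\ge0$ and all $u,u'\in U_K$,
$$J\prod_s(1-z_s)^{-C_1}\,\nu(dr)\le Cn^{k/2}\prod_s(1-\rho_s^2)^{-C}\,e^{-cn|r|^2}dr.\tag{10}$$
To see this, apply (7) and substitute $1-z_s=(1-\rho_s^2)/(1+w_s)$. This leaves a bounded power of $1-\rho_s^2$ times $(1+w_s)^{-(n_s-C')/2}$, for a constant $C'$. Then apply Proposition 4 with $\lambda_s'=(n_s-C')/n$.

## 4. Decorrelation of the determinants

In the next two lemmas, $\gamma$ is a standard Gaussian measure in any dimension and $G\sim\gamma$. The function $F$ is a continuous log-concave probability density with respect to $\gamma$, of at most polynomial growth. Put $\operatorname{Ent}F=\int F\log F\,d\gamma$.

**Lemma 5.** Let $M\sim F\gamma$ be independent of $G$. For $0<\tau<1$, let $F_\tau$ be the $\gamma$-density of $\sqrt\tau M+\sqrt{1-\tau}\,G$. Then
$$\operatorname{Ent}F_\tau\le\tfrac\tau2|\mathbb EM|^2+\tau^2\operatorname{Ent}F.$$

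*Proof.* We use Föllmer's process; see [L, EM]. Let $\Psi(t,x)=\log\mathbb EF(x+\sqrt{1-t}\,G)$. Then $F_\tau(x)=e^{\Psi(\tau,\sqrt\tau x)}$ and
$$\partial_t\Psi+\tfrac12\operatorname{tr}\nabla^2\Psi+\tfrac12|\nabla\Psi|^2=0.$$
Weight the law of a Brownian motion $\beta$ by $F(\beta_1)$. Under the new measure, $d\beta_t=v_t\,dt+d\tilde\beta_t$, where $v_t=\nabla\Psi(t,\beta_t)$ and $\tilde\beta$ is a Brownian motion. Note that $v_0=\mathbb EM$.

Let $\Theta_t=\nabla^2\Psi(t,\beta_t)$. We have $\Theta_t\preceq0$ by Prékopa's theorem. Also $\Theta_t\succeq-(1-t)^{-1}$, since $\Psi+|x|^2/(2(1-t))$ is a log-Laplace transform. Itô's formula gives
$$dv_t=\Theta_t\,d\tilde\beta_t,\qquad d\Theta_t=-\Theta_t^2\,dt+d(\text{local martingale}).$$
Because $\operatorname{tr}\Theta_t^3\le0$, the process $\operatorname{tr}\Theta_t^2$ is a local submartingale. It is bounded on compact subintervals of $[0,1)$, so $\chi(t)=\mathbb E\operatorname{tr}\Theta_t^2$ is nondecreasing. By Itô's formula again,
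$$\operatorname{Ent}F_\tau=\mathbb E\Psi(\tau,\beta_\tau)=\frac12\int_0^\tau\mathbb E|v_t|^2dt=\frac\tau2|v_0|^2+\frac{\tau^2}2\int_0^1(1-a)\chi(\tau a)\,da.$$
The last integral increases with $\tau$. Its limit as $\tau\uparrow1$ is at most $2\operatorname{Ent}F$, because $\operatorname{Ent}F_\tau\le\operatorname{Ent}F$ by Jensen's inequality. ∎

**Lemma 6.** If $D=\operatorname{Ent}F$ and $q\ge1$, then $\log\|F\|_{L^q(\gamma)}\le C_q(\sqrt D+D)$, where $C_q$ depends only on $q$.

*Proof.* Let $\Phi_{\rm G}$ be the standard normal distribution function. Ehrhard's inequality [E] says that $\Phi_{\rm G}^{-1}\circ\gamma$ is concave under Minkowski combinations of convex sets. As in [PV], apply it to the sets $\{\log F\ge a\}$. It shows that $\log F(G)$ has the law of $\psi(Z)$, where $Z\sim N(0,1)$ and $\psi:\mathbb R\to[-\infty,\infty)$ is concave and nondecreasing.

Suppose first that $D$ is below a small absolute constant $D_0$. Pinsker's inequality gives $\mathbb E|e^{\psi(Z)}-1|\le\sqrt{2D}$. Monotonicity then gives $-C\sqrt D\le\psi(0)\le\psi(1)\le C\sqrt D$. By concavity, $\psi(z)\le C\sqrt D(1+|z|)$ for all $z$.

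Now suppose $D\ge D_0$. The entropy inequality gives $\mathbb E[Z^2e^{\psi(Z)}]\le4D+4\log\mathbb Ee^{Z^2/4}\le CD$. So there is $z_1=C\sqrt D\ge1$ with $\mathbb E[e^{\psi(Z)};Z\le z_1]\ge\frac12$, whence $\psi(z_1)\ge-\log2$. Also $\psi(2z_1)\le-\log\mathbb P(Z\ge2z_1)\le CD$. By concavity, $\psi(z)\le CD+C\sqrt D|z|$ for all $z$.

In both cases, integrating $e^{q\psi}$ finishes the proof. ∎

**Proposition 7.** Fix $K$ and put $\tau=\max_s|r_s|$. The following hold uniformly in $u,u'\in U_K$.

(a) For all $r\in(-1,1)^k$, $\ \Lambda\le e^{o(n)}\prod_s(1-z_s)^{-C}$.

(b) For every $\varepsilon>0$ there is $\tau_0>0$ such that $\Lambda\le e^{\varepsilon(1+n\tau^2)}$ for all large $n$ and all $\tau\le\tau_0$.

*Proof.* By the independence described in Section 3, the pairs $(W_i,W_i')$, $i=0,1,2$, are independent under $\mathbb E_*$. The conditioning does not affect $(W_2,W_2')$.

(a) As in [AC], Fischer's determinant inequality gives $f_u(W)\le\|u-W_0\|^kf_u(W_2)$. The conditional covariances of $W_0$ and $W_0'$ are bounded. By (7), their conditional means are at most $C\sqrt n\prod_s(1-z_s)^{-C}$. Cauchy–Schwarz and Lemma 3(i) give (a).

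(b) Work in standard coordinates and define the log-concave density
$$F(a_0,a_1,a_2)=\mathbb Ef_u\big(a_0,a_1,\sqrt\tau a_2+\sqrt{1-\tau}\,G\big)/m(u).$$
Define $F'$ in the same way from $u'$.

*Step 1: $F$ has small entropy.* By Jensen's inequality and Lemma 3(i),
$$D_u:=\operatorname{Ent}(f_u/m(u))\le2\log(\|f_u\|_2/m(u))=o(n).$$
Let $M\sim\mu_u$ and $M^\tau=\sqrt\tau M+\sqrt{1-\tau}\,G$. For a function of $(M,M^\tau)$, write $\mathrm{KL}[\cdot]$ for the entropy of its law relative to its law when $M\sim\gamma$. Then $\mathrm{KL}[M,M^\tau]=D_u$.

Choose $n_*=\min_sn_s$ disjoint index sets, each with one index from each species, the first being the in-plane indices. Let $M^{[i]}$ collect the entries in the rows of the $i$th set. Each entry belongs to at most two of these collections.

Shearer's inequality says that, relative to a product measure, the entropies of marginals covering each coordinate at most twice sum to at most twice the total entropy. When $M\sim\gamma$, the entries of $M$ are independent given $M^\tau$. Applying the inequality conditionally on $M^\tau$ gives
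$$\sum_{i\le n_*}\big(\mathrm{KL}[M^{[i]},M^\tau]-\mathrm{KL}[M^\tau]\big)\le2D_u.$$
All the terms are equal by symmetry.

The measure $F\gamma$ is the law of $(M_0,M_1,M_2^\tau)$, which is a function of $(M^{[1]},M^\tau)$. Lemmas 5 and 3(ii) therefore give
$$D:=\operatorname{Ent}F\le CK^2\tau+\tau^2D_u+2D_u/n_*=o(1)\,(1+n\tau^2).\tag{11}$$
This is uniform in $\tau$, because $2\tau\le n^{-1/2}(1+n\tau^2)$.

*Step 2: separating the two points.* Corresponding coordinates of $W_2$ and $W_2'$ have correlation $\xi(r)/(r_sr_t)$. This is a monomial of degree $P-2\ge1$, so its modulus is at most $\tau$. We can therefore write
$$W_2=\sqrt\tau\,\hat W+\sqrt{1-\tau}\,G,\qquad W_2'=\sqrt\tau\,\hat W'+\sqrt{1-\tau}\,G'.$$
Here $G$, $G'$ and $(\hat W,\hat W')$ are independent, and each of the four vectors is standard Gaussian. Integrating out $G,G'$ and applying Cauchy–Schwarz gives
$$\Lambda^2\le\mathbb E_*F(W_0,W_1,\hat W)^2\cdot\mathbb E_*F'(W_0',W_1',\hat W')^2.$$
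By symmetry, it suffices to bound the first factor by $e^{\varepsilon(1+n\tau^2)}$.

*Step 3: the block $W_1$.* Row $j$ of $W_1$ is independent of $X_j$. Its covariance with $X_j'$ comes from one derivative of $\rho_{s(j)}$, so it is $O(\tau^{P-2})=O(\tau)$. For small $\tau$, the rows are thus conditionally independent centered Gaussians with covariances between $(1-C\tau^2)\mathrm{Id}$ and $\mathrm{Id}$.

The density of $N(0,1-\eta)$ relative to $N(0,1)$ has $L^2$ norm $(1-\eta^2)^{-1/4}$. By Cauchy–Schwarz,
$$\mathbb E_*F(W_0,W_1,\hat W)^2\le e^{Cn\tau^4}\,\mathbb E_*h(W_0)^{1/2},\qquad h(a):=\int F(a,a_1,a_2)^4\,d\gamma(a_1,a_2).$$

*Step 4: the corner $W_0$.* Its conditional law may be singular, so we bound $h$ pointwise. The function $h$ is log-concave on a space of dimension at most $k^2$.

Let $Z$ have the first marginal law of $F\gamma$, with $\gamma$-density $F_0$. Since $h\ge F_0^4$, we have $\mathbb E\log h(Z)\ge0$. By a change of variables, the law of $(a+Z)/2$ has entropy at most $D+k^2+|a|^2/4$ relative to $\gamma$. For $q\ge2$, concavity and the entropy inequality give
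$$\tfrac12\log h(a)\le\mathbb E\log h\Big(\frac{a+Z}2\Big)\le\log\|h\|_q+\frac{D+k^2+|a|^2/4}q.$$
Moreover $\|h\|_q\le\|F\|_{4q}^4$.

Before conditioning, $W_0$ is independent of $Y$, and its covariance with $H(\sigma')$ is $O(\tau^{P-2})=O(\tau)$. Also $Q=O(\tau)$. Hence the conditional mean of $W_0$ is $O(\tau\sqrt n)$, and its conditional covariance is at most $\mathrm{Id}$. Therefore $\mathbb E_*e^{|W_0|^2/(4q)}\le e^{C(1+n\tau^2)/q}$.

Combining these bounds with Lemma 6,
$$\log\mathbb E_*F(W_0,W_1,\hat W)^2\le Cn\tau^4+C_q(\sqrt D+D)+\frac Cq(1+n\tau^2),$$
where $C$ does not depend on $q$. Choose $q$ large and $\tau_0$ small, and then use (11). ∎

**Corollary 8.** Let $\mathcal R_n=\{r\in(-1,1)^k:1-\rho_s^2>n^{-4}\text{ for all }s\}$. Uniformly in $u,u'\in U_K$,
$$\int_{\mathcal R_n}J\Lambda\,d\nu\le1+o(1).$$
For each fixed $\eta>0$, the contribution of $|r|>\eta$ is $o(1)$.

*Proof.* By (10) and Proposition 7(a), the region $|r|>\eta$ contributes at most $e^{-cn\eta^2+o(n)}$. If $\eta$ is small, (10) and Proposition 7(b) bound the contribution of $R/\sqrt n<|r|\le\eta$ by $C\int_{|a|>R}e^{-c|a|^2/2}da$.

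Finally, suppose $|r|\le R/\sqrt n$. Then $\rho_s=O(|r|^2)$, $Q_{00}=O(|r|^3)$, $Q_{0s}=O(|r|^2)$ and $Q=O(|r|)$. By (6), $d_\pm\to1$ and $1/A_\pm=O(|r|^3)$. Thus $J\to1$, while $\Lambda\le1+o(1)$ by Proposition 7(b). Let $n\to\infty$ and then $R\to\infty$. ∎

## 5. Proof of Theorem 1

Call a local maximum *good* if its value $u$ lies in $U_K$ and $u-W\succeq1/n$.

Let $\mathcal G$ be the event that the injective norm of $T$ is at most $C_2\sqrt n$. On $\mathcal G$, the derivatives of $H$ of order at most three have norm $O(\sqrt n)$. Bézout's theorem, applied to the Lagrange equations, bounds the number of nondegenerate critical points by $P^{n+2k}$. By a net argument, we can choose $C_2$ so large that
$$P^{n+2k}\,\mathbb P(\mathcal G^c)\to0.\tag{12}$$

**Lemma 9.** Almost surely on $\mathcal G$, any two good maxima in different orbits have overlap in $\mathcal R_n$.

*Proof.* By Taylor's formula, no other critical point lies within distance $cn^{-3/2}$ of a good maximum.

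Suppose two good maxima $\sigma,\sigma'$ satisfy $1-\rho_s^2\le n^{-4}$ for some $s$. Then $\sigma'_t$ is within $Cn^{-2}$ of $\pm\sigma_t$ for every $t\ne s$, and also for $t=s$ if $p_s\ge2$.

If $p_s=1$, criticality gives $\nabla_sH(\sigma)=H(\sigma)\sigma_s$, where $\nabla_s$ is the Euclidean gradient in $\sigma_s$. The left side is a multihomogeneous, $C\sqrt n$-Lipschitz function of the other species alone, and $H(\sigma)\ge c\sqrt n$. So the same conclusion holds for $t=s$.

A sign change of $\sigma'$ is thus a critical point within $Cn^{-2}$ of $\sigma$, and must equal $\sigma$. Both values are positive, so the two maxima lie in the same orbit.

It remains to exclude critical pairs with all $|\rho_t|<1$ and some $|r_s|=1$. The pairs of points with such overlaps form finitely many manifolds of dimension at most $2n-\min_sn_s$. On each of them, the components of the two gradients in the spaces $\Pi_t^\perp$ form a nondegenerate Gaussian vector of dimension at least $2n-2k$. A smooth nondegenerate Gaussian field with more components than variables almost surely has no zero [AW, Proposition 6.11]. ∎

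Assume $\mathbb E\mathcal N(u_n)\to\infty$, and fix a large $K$. Let $a_n=\int_{U_K\cap[u_n,\infty)}I$. By (5),
$$1-C/K-o(1)\le a_n/\mathbb E\mathcal N(u_n)\le1,$$
so $a_n\to\infty$.

Let $\mathcal N_*$ be $\mathbf 1_{\mathcal G}$ times the number of good maxima with value at least $u_n$. By Lemma 3(iii) and (12), $\mathbb E\mathcal N_*\sim a_n$. By Lemma 9, (8) and Corollary 8,
$$\mathbb E\mathcal N_*^2\le\kappa a_n+(1+o(1))a_n^2 .$$
Hence $\mathcal N_*/a_n\to1$ in $L^2$. Since $\mathcal N_*\le\mathcal N(u_n)$,
$$\limsup_n\ \mathbb E\left|\frac{\mathcal N(u_n)}{\mathbb E\mathcal N(u_n)}-1\right|\le\frac{2C}K.$$
Letting $K\to\infty$ proves the main assertion.

For $e>E_\infty$, Lemma 2(b) and log-concavity give $n^{-1}\log\mathbb E\mathcal N(\sqrt n\,e)\to\Sigma(y)$, which is positive if $e<E_0$. For $e\le E_\infty$, the lower bound $\Sigma(y_\infty)$ follows by monotonicity. For the upper bound, monotonicity of $m$ gives $I\le e^{C\varepsilon n}I(\sqrt n(E_\infty+\varepsilon))$ on $[u^K,\sqrt n(E_\infty+\varepsilon)]$, and (5) controls the levels below $u^K$. This proves the last assertion. Necessity is proved at the end of the next section.

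## 6. Proof of Theorem 2

Let $\vartheta(dh)=\kappa^{-1}\mathfrak c(y_0)e^{-y_0h}dh$. The intensity of $\Xi_n$ has density $I((b_n+h)/\sqrt n)/(\kappa\sqrt n)$. By Lemma 2(b) and $d\Sigma/dE=-y$, this converges locally uniformly to the density of $\vartheta$. By log-concavity, the masses of half-lines $[h,\infty)$ converge too.

So $(\Xi_n)$ is tight in the vague topology, and the Gumbel limit will follow from Poisson convergence. Let $\Xi=\sum_i\delta_{h_i}$ be a subsequential limit.

*Step 1: moments.* Restricting to good maxima and to $\mathcal G$ changes $\Xi_n$ on compact sets by $o(1)$ in $L^1$. By Lemma 9 and Corollary 8, the restricted process has second factorial moment measure at most $(1+o(1))\,\vartheta\otimes\vartheta$ on compact sets. Uniform integrability and Fatou's lemma give
$$\mathbb E\,\Xi(\varphi)=\int\varphi\,d\vartheta,\qquad\operatorname{Var}\Xi(\varphi)\le\int\varphi^2d\vartheta\tag{13}$$
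for continuous $\varphi\ge0$ of compact support. By monotone convergence, (13) extends to bounded continuous $\varphi\ge0$ in $L^1(\vartheta)$.

*Step 2: perturbation.* Fix $t,\ell>0$. Let $\tilde H$ be an independent copy of $H$, and put
$$H^t=\sqrt{1-t/n}\,H+\sqrt{t/n}\,\tilde H.$$
This field has the same law as $H$.

The number of orbits of maxima with $|\sqrt nH(\sigma)-b_n|\le\ell$ is tight. With probability tending to one, distinct such orbits have overlap $o(1)$, by Lemma 9 and Corollary 8. With probability tending to one, they also all satisfy
$$u-W\succeq c\sqrt n,\qquad n^{-1/2}\operatorname{tr}(u-W)^{-1}=E_0-y_0+o(1).$$
Indeed, by Lemma 2 these conditions fail with $\gamma$-probability $o(1)$. Since $\|f_u\|_2\le Cm(u)$, they also fail with $\mu_u$-probability $o(1)$, and Kac–Rice applies.

Take such a maximum $\sigma$, and let $\tilde X$ be the normalized gradient of $\tilde H$ there. On $\mathcal G$ and the corresponding event for $\tilde H$, Taylor's formula gives, uniformly for $|\zeta|\le R$,
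$$\sqrt nH^t\Big(\exp_\sigma\frac{\Delta^{-1/2}\zeta}{\sqrt n}\Big)=\sqrt nu-\frac{tE_0}2+\sqrt t\,\tilde H(\sigma)+\frac{\sqrt t\,\tilde X\cdot\zeta}{\sqrt n}-\frac{\zeta^T(u-W)\zeta}{2\sqrt n}+o(1).$$
With high probability $|\tilde X|\le2\sqrt n$. For a large constant $R$, the maximum over this ball is then attained in its interior.

The maximum of the two terms involving $\zeta$ is $\frac t2n^{-1/2}\tilde X^T(u-W)^{-1}\tilde X$. Given $H$, it has mean $\frac t2(E_0-y_0)+o(1)$ and variance $O(1/n)$. So $H^t$ has a local maximum within $O(n^{-1/2})$ of $\sigma$, at which
$$\sqrt nH^t=\sqrt nH(\sigma)+\sqrt t\,\tilde H(\sigma)-ty_0/2+o_{\mathbb P}(1).$$
Distinct orbits yield distinct orbits. Given $H$, their values $\tilde H(\sigma)$ are asymptotically independent standard Gaussians.

*Step 3: invariance.* Let $Z_i$ be independent standard Gaussians, independent of $\Xi$, and let $\Xi^t$ have the points $h_i+\sqrt tZ_i-ty_0/2$. Take a continuous $\varphi\ge0$ of compact support.

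Letting $n\to\infty$ and then $\ell\to\infty$ in Step 2 shows that $\Xi(\varphi)$ stochastically dominates $\Xi^t(\varphi)$. The random shift preserves $\vartheta$, because $\mathbb Ee^{y_0(\sqrt tZ-ty_0/2)}=1$. The two variables therefore have the same finite mean, and hence the same law. It follows that
$$\mathbb Ee^{-\Xi(\varphi)}=\mathbb E\prod_i\big(1-q_t(h_i)\big),\qquad q_t(h)=1-\mathbb Ee^{-\varphi(h+\sqrt tZ-ty_0/2)}.$$
Here $\int q_t\,d\vartheta=\int(1-e^{-\varphi})\,d\vartheta$ and $\sup q_t=O(t^{-1/2})$. By (13), $\Xi(q_t)$ converges in probability to this integral as $t\to\infty$. Thus
$$\mathbb Ee^{-\Xi(\varphi)}=\exp\Big(-\int(1-e^{-\varphi})\,d\vartheta\Big),$$
and $\Xi$ is Poisson with intensity $\vartheta$. This proves Theorem 2. ∎

*Necessity in Theorem 1.* Suppose $\mathbb E\mathcal N(u_n)$ is bounded along a subsequence. By the convergence of the intensities, $\sqrt nu_n-b_n$ is bounded below along it. By Theorem 2, $\mathbb P(\mathcal N(u_n)=0)$ then stays bounded away from zero, so the ratio cannot tend to one in probability. ∎
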